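\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\tphi}{\tilde\phi}
\newcommand{\tpsi}{\tilde\psi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Thermal FPUT Chains Converge to White Noise K${\bf d}$V}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The two sound waves of a Fermi-Pasta-Ulam-Tsingou chain in equilibrium at inverse temperature $\beta\to\infty$, observed on lengths $\beta^{1/3}$ and times $\beta$, are shown to converge to solutions of the Korteweg-de Vries equation started from independent white noises. The chain may be periodic or infinite, and need not be integrable. For the Toda lattice this settles a problem posed by Aggarwal and Nicoletti. We use the idea of Quastel and Valk\'o of studying white noise through its preimage under the Miura transform, applied on the lattice and at complex energy, together with a uniqueness theorem for white noise solutions.
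\end{abstract}

\maketitle

\section{The FPUT Chain and White Noise}

The Fermi-Pasta-Ulam-Tsingou chain (FPUT) is the system
\begin{equation}\label{fput}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}),\qquad n\in\mathbb Z,
\end{equation}
for stretches $r_n(s)$ and momenta $p_n(s)$. It either has period $N$ in $n$, or is infinite, in which case we write $N=\infty$. The potential $V$ is $C^4$ on an open interval containing $0$, tends to $+\infty$ at both ends, and satisfies
\begin{equation}\label{V}
\begin{gathered}
V(0)=V'(0)=0,\qquad V''(0)=1,\qquad V'''(0)=-1,\\
V(r)\ge c\min(r^2,|r|),\qquad |V'|\le Ce^{CV}
\end{gathered}
\end{equation}
for some $c,C>0$. Any values $V''(0)>0$ and $V'''(0)\neq0$ can be reduced to these by a change of units.

Under the Gibbs measure the pairs $(r_n,p_n)$ in one period are independent, with density proportional to $e^{-\beta(p^2/2+V(r))}$. An {\it equilibrium chain} is a random solution of (\ref{fput}) which has this law at every time. For $N<\infty$ it is the solution with Gibbs initial data. For $N=\infty$ we allow any such process, for instance a limit point of the periodic ones.

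Let $h>0$ be small and $\beta=2h^{-3}$. The right and left moving {\it sound waves} of an equilibrium chain are
\begin{equation}\label{fields}
u_h^\pm(x,t)=h^{-2}\big(r_n(s)\mp p_n(s)\big),\qquad s=24h^{-3}t,\quad n=\lfloor x/h\pm s\rfloor .
\end{equation}

Write $Q_\infty$ for the law of standard white noise on $\R$, and $Q_L$ for that of white noise on $[0,L)$ extended periodically. A sample has the form $u=w_x$, with $w$ continuous and $w(0)=0$. Its mean is $m(u)=w(L)/L$ if $L<\infty$, and $m(u)=0$ if $L=\infty$.

The Korteweg-de Vries equation (KdV)
\begin{equation}\label{kdv}
u_t-6uu_x+u_{xxx}=0
\end{equation}
needs an interpretation here, because white noise cannot be squared. Let $\im z>0$. We will see in Theorem \ref{riccati} that almost every $u$ has unique continuous preimages under the Miura transform,
\begin{equation}\label{miura}
u=\phi_x+\phi^2+z=\tphi_x+\tphi^2+z,\qquad \im\phi\le0\le\im\tphi .
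\end{equation}
Their difference $\rho=\phi-\tphi$ is the reciprocal of the diagonal Green function of $-\partial_x^2+u-z$. It is $C^1$ in $x$, so the product $u\rho$ is well defined. For smooth periodic solutions, KdV gives the conservation law $\rho_t=((2u+4z)\rho)_x$; see \cite{KV}.

A {\it white noise solution} of KdV is a process $u$ with paths in $C(\R;H^{-1}_\loc(\R))$ such that each $u(t)$ has law $Q_L$ and
\begin{equation}\label{green}
\la\rho(t_2)-\rho(t_1),\xi\ra=-\int_{t_1}^{t_2}\la(2u+4z)\rho,\xi'\ra\,dt
\end{equation}
almost surely, for each $z$ with $\im z>0$, each $\xi\in C_c^\infty(\R)$, and each $t_1,t_2$.

\begin{thm}\label{flow}
For every $L\in(0,\infty]$ a white noise solution exists. There is a measurable map $u_0\mapsto(\mathcal S_tu_0)_{t\in\R}$ such that every white noise solution satisfies $u(t)=\mathcal S_tu(0)$ for all $t$, almost surely.
\end{thm}

The main theorem says that this flow is the scaling limit of the chain.

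\begin{thm}\label{main}
Assume {\rm(\ref{V})}, and let $h\to0$ with $hN\to L\in(0,\infty]$. For every $\alpha>1/2$, the pair $(u_h^+,u_h^-)$ converges in law in $C(\R;H^{-\alpha}_\loc(\R))^2$ to
\begin{equation}\label{limit}
U^\pm(x,t)=(\mathcal S_{\pm t}u_0^\pm)\big(x\pm6m(u_0^\mp)t\big),
\end{equation}
where $u_0^+$ and $u_0^-$ are independent with law $Q_L$. If the chains are coupled so that $u_h^\pm(0)\to u_0^\pm$ in probability, then the convergence is in probability.
\end{thm}

Thus on the line the two waves become independent. On the circle each feels the other only through a constant change of speed.

\medskip

{\it Remarks.} 1. $\mathcal S_t$ agrees with the known flows. Take $L=1$. Kappeler and Topalov \cite{KT} extended KdV continuously from smooth functions to $H^{-1}(\mathbb T)$. Quastel and Valk\'o \cite{QV} proved that the extension preserves mean zero white noise, and hence $Q_1$, by a Galilean transformation. For nonreal $z$, Floquet theory shows that $u\mapsto\rho$ is continuous from $H^{-1}(\mathbb T)$ to $H^1(\mathbb T)$. So (\ref{green}) is inherited from smooth solutions, and Theorem \ref{flow} applies. On the line, Killip, Murphy and Vi\c san \cite{KMV} constructed a flow preserving $Q_\infty$, and the formulation (\ref{green}) is taken from their work. (By analyticity, it suffices to know it on a set of $z$ with a nonreal accumulation point.) Neither identification is used in our proofs.

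2. For the Toda lattice, $V(r)=e^{-r}+r-1$, the convergence of thermal equilibrium to white noise KdV is stated as an open problem by Aggarwal and Nicoletti \cite[Section 1.3]{AN}, who attribute the prediction to \cite{Sa,MQR}. Theorem \ref{main} also covers non-integrable chains, such as $V=r^2/2-r^3/6+br^4$ with $b>1/72$, and the nearest neighbor Lennard-Jones chain at positive pressure.

3. The passage from FPUT to KdV goes back to Zabusky and Kruskal \cite{ZK}. It was justified for smooth data by Schneider and Wayne \cite{SW} and by Bambusi and Ponno \cite{BP}, and the regularity was lowered in \cite{HKY,KY}. The strongest results we know on the line are those of Koch and Liu \cite{KL1,KL2}, who treat FPUT for all times in $L^2(\R)$ and for short times in low regularity spaces $H^s(\R)$. Those data decay at infinity, while the periodic result \cite{KY} requires positive regularity. Gibbs data have neither property. For Gibbs data, Grava, Maspero, Mazzuca and Ponno \cite{GMMP} showed that the Toda integrals are almost conserved by FPUT up to times $\beta^{1-\epsilon}$. Theorem \ref{main} determines the long waves themselves, up to any fixed multiple of the time $\beta$. It gives no rate, and says nothing about longer times or about the case $V'''(0)=0$.

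4. The variables $\la u_h^\pm(t),\xi\ra$ have bounded moments, so all smeared space-time correlations of the sound waves converge too. One can also leave equilibrium. Suppose that the law of the chain is multiplied by uniformly integrable densities $Z_h$, and that the initial fields then converge in law to some $(u_0^+,u_0^-)$. Taking joint limit points of $(Z_h,u_h^+,u_h^-)$ in equilibrium shows that the limit is still (\ref{limit}). For example, adding $h^2g(hn)$ to $p_n(0)$, with $g$ a test function, gives white noise plus the profiles $\mp g$.

5. The idea of \cite{QV}, which builds on \cite{CM}, is that the Miura preimage of white noise is as regular as Brownian motion and evolves by the modified KdV equation (mKdV), whose nonlinearity then makes classical sense. We take $z$ nonreal because on the line the spectrum fills $\R$. The Toda lattice has an exact Miura transform \cite{KvM}, and each edge of the spectrum of its Lax matrix carries one sound wave \cite{BKP}. As in \cite{FFM,GMMP}, we apply these Toda objects to a chain which is not Toda. The forces differ by the discrete gradient of a term of size $r^3\approx h^{9/2}$. This moves $\phi$ at rate $h^{7/2}$, and so by only $h^{1/2}$ in time $h^{-3}$.

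All bounds come from the invariance of the Gibbs measure, and the limit is identified by a uniqueness theorem. This scheme is familiar from energy solutions of the KPZ equation \cite{GJ,GP}. Our uniqueness proof adapts Bennewitz's entire function argument for the Borg-Marchenko theorem \cite{Be}. Uniqueness of bounded solutions of KdV was proved, by a different method, in \cite{CKV}.

\section{The Miura Transform and White Noise}

From now on $X=O(A)$ means that $(\mathbb E|X|^q)^{1/q}\le C_qA$ for every $q<\infty$. For lattice quantities this is required once $h$ is small, depending on $q$. Constants may depend on $V$ and $L$, and on $z$ unless we say otherwise. We write $\delta=\im z$.

Let $u=w_x$ with $w$ real and continuous, and set $W(x)=\sup_{|y-x|\le1}|w(y)-w(x)|$. The equation
\begin{equation}\label{hill}
-\psi''+u\psi=z\psi
\end{equation}
is a first order system with continuous coefficients for $(\psi,\psi'-w\psi)$. Its solutions are $C^1$, and
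\[
\psi'(y)-\psi'(x)=(w(y)-w(x))\psi(y)-\int_x^y\big[(w-w(x))\psi'+z\psi\big].
\]
Hence they are nearly affine on short intervals. Precisely, if $\epsilon\le1$ and $\vartheta=\epsilon W(x)+\epsilon^2|z|$ is less than a small absolute constant, then for $|y-x|\le\epsilon$,
\begin{equation}\label{affine}
|\psi(y)-\psi(x)-(y-x)\psi'(x)|+\epsilon|\psi'(y)-\psi'(x)|
\le C\vartheta\big(|\psi(x)|+\epsilon|\psi'(x)|\big).
\end{equation}

\begin{thm}\label{riccati}
Suppose that $W(x)\le C(1+|x|)^{1/3}$, as is true $Q_L$-almost surely, and let $\delta>0$. Then {\rm(\ref{miura})} has unique continuous solutions $\phi,\tphi$ on $\R$. With $K=1+|z|^{1/2}+W(x)$ and absolute constants,
\begin{equation}\label{apriori}
|\phi(x)|\le CK^3/\delta,\qquad |\im\phi(x)|\ge c\,\delta/K,
\end{equation}
and the same bounds hold for $\tphi$.
\end{thm}

\begin{proof}
By reflection we need only treat $\phi$. If $\phi$ is a solution then $\psi=\exp\int\phi$ solves (\ref{hill}), and
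\begin{equation}\label{weyl}
(\im\bar\psi\psi')'=-\delta|\psi|^2 .
\end{equation}
Normalize $\psi(x)=1$ and take $\epsilon=c_0/K$ with $c_0$ small. Since $\im\phi(x-\epsilon)\le0$, (\ref{weyl}) and (\ref{affine}) give
\[
|\phi(x)|\ge-\im\phi(x)\ge\delta\int_{x-\epsilon}^x|\psi|^2\ge c\,\delta\big(\epsilon+\epsilon^3|\phi(x)|^2\big),
\]
which proves (\ref{apriori}).

For existence, solve (\ref{hill}) with $(\psi,\psi')=(1,-i)$ at $-R$. By (\ref{weyl}), $\psi$ has no zero to the right of $-R$, and $\phi_R=\psi'/\psi$ has negative imaginary part there. So (\ref{apriori}) holds for $\phi_R$ on $[1-R,\infty)$. As $(\phi_R-w)'=-\phi_R^2-z$, a subsequence converges locally uniformly when $R\to\infty$.

If $\phi_1,\phi_2$ are two solutions, then $\psi_1,\psi_2\in L^2(-\infty,0)$ by (\ref{weyl}), and $(\phi_1-\phi_2)\psi_1\psi_2$ is constant. Were the constant nonzero, (\ref{apriori}) would give $|\psi_1\psi_2|\ge c/(1+|x|)$, which is not integrable.
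\end{proof}

Put $\sigma=\phi+\tphi$. Subtracting and adding the two equations (\ref{miura}) gives $\rho_x=-\rho\sigma$ and $4(u-z)=2\sigma_x+\sigma^2+\rho^2$. Therefore
\begin{equation}\label{urho}
4(u-z)\rho=\rho^3+3\rho\sigma^2-2\rho_{xx}.
\end{equation}
Under $Q_L$ we have $W=O(1)$, and so for $|x-y|\le1$,
\begin{equation}\label{static}
\phi,\ \tphi,\ 1/\rho=O(1),\qquad \phi(x)-\phi(y),\ \tphi(x)-\tphi(y)=O(|x-y|^{1/2}).
\end{equation}
In particular the integrand of (\ref{green}) has bounded moments.

We also need large $z$. Let $\Sigma=\{|z|\ge1,\ \pi/8\le\arg z\le7\pi/8\}$, and let $\kappa=\sqrt{-z}$ with $\re\kappa>0$. On $\Sigma$, both $\re\kappa$ and $-\im\kappa$ are at least $|\kappa|/6$.

\begin{thm}\label{largez}
Under $Q_L$, uniformly in $x\in\R$ and $z\in\Sigma$,
\[
\phi-\kappa=O(|\kappa|^{-1/2}),\qquad \tphi+\kappa=O(|\kappa|^{-1/2}),\qquad \kappa/\rho=O(1).
\]
\end{thm}

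\begin{proof}
From (\ref{apriori}) we get $\phi=O(|\kappa|)$, and also the third claim, since $|\rho|\ge|\im\phi|$. By symmetry it remains to estimate $\phi(0)-\kappa$.

For $x\in[-1,0]$ let $\zeta(x)=\int_{-1}^xe^{-2\kappa(x-x')}dw(x')$. This Gaussian variable is $O(|\kappa|^{-1/2})$, and integration by parts gives $\sup|\zeta|\le CW(0)$. The event $\sup|\zeta|>|\kappa|/12$ therefore has probability at most $Ce^{-c|\kappa|^2}$, and its contribution is negligible.

Off this event, $y=\phi-\zeta$ satisfies $|y+\kappa|\ge|\kappa|/12$, because $\im\phi\le0$. Hence $\mu=(y-\kappa)/(y+\kappa)$ is bounded. From $y'=\kappa^2-y^2-2\zeta(y-\kappa)-\zeta^2$ we obtain $|\mu'+2\kappa\mu|\le C|\zeta|$, and so
\[
|\mu(0)|\le Ce^{-|\kappa|/3}+C\int_{-1}^0e^{|\kappa|x/3}|\zeta(x)|\,dx=O(|\kappa|^{-3/2}).
\]
Now use $\phi-\kappa=\zeta+\mu(y+\kappa)$.
\end{proof}

\section{Modified K${\rm d}$V and Uniqueness}

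\begin{thm}\label{mkdvthm}
Let $u$ be a white noise solution and fix $z$. Then $w,\phi,\tphi$ and $1/\rho$ have versions continuous in $(x,t)$. Almost surely, both $\phi$ and $\tphi$ solve
\begin{equation}\label{mkdv}
\phi_t+\phi_{xxx}=(2\phi^3+6z\phi)_x
\end{equation}
in the sense of distributions.
\end{thm}

\begin{proof}
Let $\tau=|t-t'|\le1$. By (\ref{green}), (\ref{urho}) and (\ref{static}), for $\xi$ supported in an interval of bounded length,
\begin{equation}\label{increment}
\la\rho(t)-\rho(t'),\xi\ra=O(\tau\|\xi\|_{C^5}).
\end{equation}
Let $\xi_\epsilon$ be a mollifier of width $\epsilon$ centered at $x$. By (\ref{static}) and $\rho_x=-\rho\sigma$,
\[
\rho(x)=\la\rho,\xi_\epsilon\ra+O(\epsilon^{1/2}),\qquad
(\rho\sigma)(x)=\la\rho,\xi_\epsilon'\ra+O(\epsilon^{1/2}).
\]
So the time increments of $\rho(x)$ and $(\rho\sigma)(x)$ are $O(\epsilon^{1/2}+\tau\epsilon^{-7})$, which is $O(\tau^{1/16})$ for $\epsilon=\tau^{1/8}$. Since $1/\rho=O(1)$, the same bound follows for $1/\rho,\sigma,\phi,\tphi$, and then, for bounded $x$, for $w(x)=\phi(x)-\phi(0)+\int_0^x(\phi^2+z)$. Kolmogorov's criterion gives the continuous versions. They satisfy (\ref{miura}) at all times.

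Write $\mathcal A=\partial_t+\partial_x^3$. By (\ref{urho}), equation (\ref{green}) reads
\[
\mathcal A\rho=(\rho B)_x,\qquad B=\tfrac32\sigma^2+\tfrac12\rho^2+6z.
\]
This is the difference of the equations (\ref{mkdv}) for $\phi$ and $\tphi$. To get their sum we use a chain rule. Suppose that $Y,Y_x,B_0,B_1$ are continuous, that $\mathcal AY=B_0+\partial_xB_1$, and that $H$ is holomorphic near the range of $Y$. Then
\begin{equation}\label{chain}
\mathcal AH(Y)=H'(Y)\mathcal AY+\tfrac32\big(H''(Y)Y_x^2\big)_x-\tfrac12H'''(Y)Y_x^3 .
\end{equation}
Indeed, this holds for mollifications of $Y$, and every term passes to the limit. Since $\rho\ne0$ and $\im\rho\le0$, we may take $Y=\rho$ and $H=\log$. The result is
\[
\mathcal A\log\rho=B_x-\sigma B-\tfrac32(\sigma^2)_x+\sigma^3
=-\big(\tfrac12\sigma^3+\tfrac32\sigma\rho^2+6z\sigma\big).
\]
Applying $-\partial_x$ gives $\mathcal A\sigma=(2\phi^3+2\tphi^3+6z\sigma)_x$, as required.
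\end{proof}

\begin{thm}\label{unique}
Let $u_1,u_2$ be white noise solutions on one probability space, with $u_1(0)=u_2(0)$. Then $u_1=u_2$ almost surely.
\end{thm}

\begin{proof}
The first three steps concern a single solution.

{\it Step 1: a linear equation.} By (\ref{mkdv}), the distribution $\mathcal A\int_0^x\phi-2\phi^3-6z\phi$ does not depend on $x$. Testing in $x$ shows that it is the derivative of a continuous function of $t$. So there is a continuous $\Phi$ with
\[
\Phi_x=\phi,\qquad \mathcal A\Phi=2\phi^3+6z\phi,\qquad\Phi(0,0)=0.
\]
The function $\psi=e^\Phi$ solves (\ref{hill}) at each time, and (\ref{chain}) gives
\[
\mathcal A\psi=\tfrac32(\phi^2\psi)_x+\tfrac32\phi^3\psi+6z\psi_x.
\]
Here $y=\phi-w$ is $C^1$ in $x$ with $y_x=-\phi^2-z$, so that $(y^2\psi)_x+\phi^3\psi=w^2\psi_x-2zy\psi$. Using $y\psi=\psi_x-w\psi$, we arrive at
\begin{equation}\label{lax}
\mathcal A\psi=\tfrac32(2w\psi_x-w^2\psi)_x+\tfrac32w^2\psi_x+3z(\psi_x+w\psi).
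\end{equation}
This equation is linear in $\psi$, and makes sense for every complex $z$. In the same way $\tphi$ gives a second solution $\tpsi=e^{\tilde\Phi}$ of (\ref{hill}) and (\ref{lax}).

{\it Step 2: large $z$.} Let $\eta=\phi-\kappa$ and $\Theta=\Phi-\kappa x+4\kappa^3t$. Then
\[
\Theta_x=\eta,\qquad \Theta_t=6\kappa\eta^2+2\eta^3-\eta_{xx}.
\]
Fix an even $\xi\in C_c^\infty(-1,1)$ with integral $1$, and fix $(x,t)$. Each $u(t)$ has law $Q_L$, so Theorem \ref{largez} applies at all times. The second equation shows that $\la\Theta(t)-\Theta(0),\xi\ra=O(1)$. The first shows that $\Theta(x,t)-\la\Theta(t),\xi\ra$ and $\la\Theta(0),\xi\ra$ are $O(1)$. Treating $\tilde\Phi$ likewise, we have uniformly in $z\in\Sigma$
\begin{equation}\label{phase}
\Phi(x,t)=\kappa x-4\kappa^3t+O(1),\qquad\tilde\Phi(x,t)=-\kappa x+4\kappa^3t+O(1).
\end{equation}

{\it Step 3: continuation in $z$.} Fix a sample and restrict to $|t|\le T$. Constants in this step may depend on both. Let $Y(x,t,z)$ be the row formed by the solutions of (\ref{hill}) at time $t$ with $(\psi,\psi')=(1,0)$ and $(0,1)$ at $x=0$. It is entire in $z$ of order at most $1$, and real for real $z$.

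Given $R\ge1$, let $\epsilon=c_0R^{-1/2}$ and
\[
\Lambda\psi=\Big(\int\xi(x)\psi(\epsilon x)\,dx,\ \int\xi(x)\,\epsilon\psi_x(\epsilon x)\,dx\Big).
\]
If $c_0$ is small and $|z|\le R$, then by (\ref{affine}) the matrix which takes $(\psi(0),\epsilon\psi'(0))$ to $\Lambda\psi$, on solutions of (\ref{hill}), is within $1/2$ of the identity. Thus $\Lambda\psi$ determines $\psi$, holomorphically in $z$. Testing (\ref{lax}) now shows that a common solution of (\ref{hill}) and (\ref{lax}) satisfies
\[
\frac d{dt}\Lambda\psi=A(t,z)\Lambda\psi,\qquad\|A\|\le C\epsilon^{-3},
\]
where the $2\times2$ matrix $A$ is continuous in $t$, holomorphic in $|z|<R$, and real for real $z$. Solving this system produces a matrix $M(t,z)$, holomorphic in $|z|<R$, real for real $z$, and bounded by $e^{CR^{3/2}}$, such that
\begin{equation}\label{YM}
\psi=YM\binom1{\phi(0,0)},\qquad\tpsi=YM\binom1{\tphi(0,0)}.
\end{equation}
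For each $z$ with $\im z>0$ and $|z|<R$ this holds almost surely, and determines $M(t,z)$. Using a countable dense set of $z$, we see that the matrices obtained from different $R$ agree. So $M$ is entire of order at most $3/2$.

{\it Step 4: comparison.} Fix $(x,t)$, and let $D(z)$ be the determinant whose rows are $Y_1M_1$ and $Y_2M_2$, the subscripts referring to $u_1,u_2$. It is entire of order at most $3/2$, and $D(\bar z)=\overline{D(z)}$. The initial data agree, so (\ref{YM}) gives
\begin{equation}\label{det}
\rho(0,0)D(z)=\tpsi_1\psi_2-\psi_1\tpsi_2 .
\end{equation}
The leading terms of (\ref{phase}) cancel in both products. Since $\kappa/\rho(0,0)=O(1)$, we get $\log^+|\kappa D(z)|=O(1)$ uniformly on $\Sigma$.

For $k\ge1$, let $S_k$ be the supremum of $\log^+|\kappa D|$ over the parts of the rays $\arg z=\pi/4,\,3\pi/4$ where $2^k\le|z|\le2^{k+1}$. The function is subharmonic in the upper half plane, so averaging over discs of radius $|z|/4$ gives $\mathbb ES_k^2\le C$. Hence almost surely $\sum S_k^2/k^2<\infty$, and $S_k=o(k)$. As $|\kappa|\ge2^{k/2}$ there, $D\to0$ along these two rays and their conjugates. The four rays bound sectors of opening $\pi/2$, and the order of $D$ is less than $2$. The theorems of Phragm\'en-Lindel\"of and Liouville give $D\equiv0$.

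Take $z=i$. By (\ref{det}), $\psi_1/\tpsi_1=\psi_2/\tpsi_2$ at rational $(x,t)$, hence everywhere. The logarithmic derivative in $x$ gives $\rho_1=\rho_2$, and $\rho$ determines $\sigma$, $\phi$ and $u$.
\end{proof}

\section{The Miura Transform on the Lattice}

Put $a_n=e^{-r_n/2}$ and $f_n=V'(r_n)-1+a_n^2$. Then (\ref{fput}) becomes
\begin{equation}\label{flaschka}
\dot a_n=\tfrac12a_n(p_n-p_{n+1}),\qquad\dot p_n=a_{n-1}^2-a_n^2+f_n-f_{n-1},
\end{equation}
which is the Toda lattice when $f=0$. By (\ref{V}) and Laplace's method, $\beta\,\mathbb Er_n^2\to1$ and
\begin{equation}\label{sizes}
\begin{gathered}
r_n,\ p_n=O(h^{3/2}),\qquad a_n^{\pm1}=1\mp\tfrac12r_n+O(h^3),\\
V'(r_n)=r_n+O(h^3),\qquad f_n=O(h^{9/2}).
\end{gathered}
\end{equation}
Also $\mathbb EV'(r_n)=0$, so $|\mathbb Er_n|\le Ch^3$. The Burkholder and Doob inequalities then give, for bounded $hk$,
\begin{equation}\label{sums}
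\max_{j\le k}\ h^{-1}|r_{n+1}+\dots+r_{n+j}|=O((hk)^{1/2}),
\end{equation}
and likewise for $p$. (For $N<\infty$, cut the sum into a bounded number of blocks shorter than the period.) These bounds, and those below, are uniform in $n$ and $s$, because the law does not depend on $s$.

Fix $z$ with $\delta>0$, let $E=2-h^2z$, and consider the Jacobi equation
\begin{equation}\label{jacobi}
a_{n-1}\psi_{n-1}+p_n\psi_n+a_n\psi_{n+1}=E\psi_n .
\end{equation}
Almost surely $\sum1/a_n$ diverges at both ends. By Weyl theory \cite[Chapter 2]{Te} there are solutions $\psi$ and $\tpsi$, unique up to constant factors and without zeros, which are square summable at $-\infty$ and $+\infty$ respectively. Define
\[
F_n=\frac{a_n\psi_{n+1}}{\psi_n}=1+h\phi_n,\qquad G_n=\frac{a_n\tpsi_{n+1}}{\tpsi_n}=1+h\tphi_n,
\]
and $\rho_n=\phi_n-\tphi_n$, $\sigma_n=\phi_n+\tphi_n$. Both $F$ and $G$ solve the lattice Miura relation
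\begin{equation}\label{dmiura}
F_n=E-p_n-a_{n-1}^2/F_{n-1}.
\end{equation}
Green's formula gives $\im\tphi_n>0$ and
\begin{equation}\label{dweyl}
b_n:=-\im\phi_n=\delta h\sum_{j\le n}|\psi_j/\psi_n|^2 .
\end{equation}

\begin{thm}\label{dstatic}
The variables $\phi_n,\tphi_n,1/\rho_n,1/F_n,1/G_n$ are $O(1)$. For $k\ge0$,
\begin{equation}\label{decay}
\psi_{n-k}/\psi_n,\quad\tpsi_{n+k}/\tpsi_n=O((1+hk)^{-1}).
\end{equation}
Moreover
\begin{align}
h^{-1}(\phi_n-\phi_{n-1})+\phi_{n-1}^2+z&=h^{-2}(r_{n-1}-p_n)+O(h^{1/2}),\label{dric}\\
h^{-1}(\rho_{n+1}-\rho_n)&=-\rho_n\sigma_n+O(h^{1/2}),\label{drho}
\end{align}
and {\rm(\ref{dric})} holds for $\tphi$ as well.
\end{thm}

\begin{proof}
Normalize $\psi_n=1$. Let $I_j=a_j(\psi_{j+1}-\psi_j)/h$ and $d_j=h^{-2}(2-p_j-a_j-a_{j-1})-z$. Then (\ref{jacobi}) says that $I_j-I_{j-1}=hd_j\psi_j$, and $I_n=\phi_n+(1-a_n)/h$. By (\ref{sizes}) and (\ref{sums}),
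\[
W=\max_{0\le k\le1/h}h|d_{n-k}+\dots+d_n|=O(1).
\]
Consider the event that $W\le h^{-1/2}$ and that $|a_j-1|\le h$ for $|j-n|\le1/h$. On it, choose $\epsilon\in h\mathbb N$ with $c_0/2\le\epsilon(1+W)\le c_0$, where $c_0$ is small. Let $U$ be the maximum of $|\psi_j|+\epsilon|I_j|$ over $0\le h(n-j)\le\epsilon$. For such $j$, summation by parts gives $|I_j-I_n|\le3WU$, and then
\[
|\psi_j-1+h(n-j)I_n|\le C(c_0+h)U .
\]
It follows that $U\le C(1+\epsilon|I_n|)$, and from (\ref{dweyl}) that
\[
|I_n|\ge b_n\ge c\,\delta(\epsilon+\epsilon^3|I_n|^2).
\]
So $|\phi_n|+1/b_n\le C(1+W)^3$ on this event. Its complement has probability smaller than any power of $h$. There we use $b_n\ge\delta h$ and $|F_n|\le|E|+|p_n|+a_{n-1}^2/(\delta h^2)$. Hence $\phi_n$ and $1/b_n$ are $O(1)$, and so is $1/\rho_n$, as $|\rho_n|\ge b_n$. Since $|F_n|\ge\delta h^2$, we also have $1/|F_n|\le2+4|\phi_n|^2/\delta=O(1)$.

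By (\ref{dweyl}), the sums $K_n=\sum_{j\le n}|\psi_j|^2$ satisfy $K_{n-1}/K_n=1-\delta h/b_n$. If $\bar b$ is the average of $b_{n-k+1},\dots,b_n$, Jensen's inequality gives
\[
\Big|\frac{\psi_{n-k}}{\psi_n}\Big|^2=\frac{b_n}{b_{n-k}}\frac{K_{n-k}}{K_n}\le\frac{b_n}{b_{n-k}}e^{-\delta hk/\bar b}.
\]
Since $\bar b=O(1)$, this proves (\ref{decay}) for $\psi$.

Reflecting the lattice preserves the law of the coefficients and exchanges $\psi$ with $\tpsi$. It turns $F$ into $a_n\tpsi_n/\tpsi_{n+1}=a_n^2/G_n$. This gives the bounds on $\tphi$, $1/G$ and $\tpsi$. Finally, (\ref{dmiura}) implies
\begin{equation}\label{exact}
F_n-F_{n-1}=-h^2z-p_n+\frac{1-a_{n-1}^2-h^2\phi_{n-1}^2}{F_{n-1}},\qquad
\frac{\rho_{n+1}}{\rho_n}=\frac{a_n^2}{F_nG_n}.
\end{equation}
Expanding with (\ref{sizes}) gives (\ref{dric}) and (\ref{drho}).
\end{proof}

We now pass to the right moving frame. For a lattice field such as $\rho_n(s)$, write $\rho_h(x,t)=\rho_n(s)$ with $s=24h^{-3}t$ and $n=\lfloor x/h+s\rfloor$. Site $n$ then occupies $[x_n,x_n+h)$, where $x_n=h(n-s)$. Let $u_h=u_h^+$ and $v_h$ be the fields obtained in this way from $h^{-2}(r_n-p_n)$ and $h^{-2}(r_n+p_n)$.

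\begin{thm}\label{dlaw}
For bounded $t_2-t_1$, and $\xi$ supported in an interval of bounded length,
\begin{equation}\label{approx}
\begin{split}
\la\rho_h(t_2)-\rho_h(t_1),\xi\ra
={}&\int_{t_1}^{t_2}\Big\{\la\rho_h^3+3\rho_h\sigma_h^2-6(u_h+v_h)\rho_h,\xi'\ra-2\la\rho_h,\xi'''\ra\Big\}dt\\
&+O(h^{1/2}\|\xi\|_{C^5}).
\end{split}
\end{equation}
\end{thm}

\begin{proof}
We first justify differentiating in time. Let a star denote evaluation at a second time $s^*$, and normalize $\psi_n=\psi_n^*=1$. Green's formula gives
\[
F_n^*-F_n=-\sum_{j\le n}(p_j^*-p_j)\psi_j\psi_j^*-\sum_{j<n}(a_j^*-a_j)(\psi_j\psi^*_{j+1}+\psi_{j+1}\psi_j^*).
\]
By (\ref{decay}) there is no boundary term, and the sums converge in $L^q(\mathbb P)$. The variables $a_j,p_j$ are $C^1$ functions of $s$ with values in $L^q(\mathbb P)$. So for fixed small $h$, $F_n$ is Lipschitz in $L^q(\mathbb P)$, uniformly in $n$, and each $\psi_j/\psi_n$ is continuous. Dividing by $s^*-s$ and using dominated convergence shows that $F_n$ is $C^1$ in $L^q(\mathbb P)$. By reflection the same is true of $G_n$.

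Let $\chi_n=a_{n-1}^2/F_{n-1}=E-p_n-F_n$, and define $e_n$ by
\[
\dot F_n=F_n(\chi_{n+1}-\chi_n)+e_n .
\]
The first equation of (\ref{flaschka}) gives $\dot\chi_n=\chi_n(F_n-F_{n-1})-(\psi_{n-1}/\psi_n)^2e_{n-1}$. Insert this and the second equation into $\dot F_n=-\dot p_n-\dot\chi_n$. The Toda terms cancel, leaving
\[
\psi_n^2e_n-\psi_{n-1}^2e_{n-1}=-\psi_n^2(f_n-f_{n-1}).
\]
Sum from $-\infty$, which is allowed by (\ref{decay}), and sum by parts:
\[
e_n=-f_n+\sum_{j<n}f_j\,\frac{\psi_j^2}{\psi_n^2}\Big(\frac{F_j^2}{a_j^2}-1\Big).
\]
The last factor is $O(h)$, and $\sum_k(1+hk)^{-2}\le C/h$. Hence $e_n=O(h^{9/2})$. The same argument applies to $G$, summing from $+\infty$. With principal logarithms, $\ell_n=\log F_n-\log G_n$ therefore satisfies
\begin{equation}\label{ldot}
\dot\ell_n=-h(\rho_{n+1}-\rho_n)+O(h^{9/2}).
\end{equation}

Next we express $\ell$ through $\rho$. Let $\theta_n=a_n\exp(-\frac12\log F_n-\frac12\log G_n)$. By (\ref{exact}), $\theta_n^2=\rho_{n+1}/\rho_n$, so that
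\[
2a_n\sinh(\ell_n/2)=h\rho_n\theta_n=\tfrac h2(\rho_n+\rho_{n+1})-\tfrac h2\rho_n(\theta_n-1)^2 .
\]
Taylor expansions in $a_n,F_n,G_n$ about $1$ are valid in the sense of $O(\cdot)$. Indeed, these variables and their inverses are $O(1)$, and they lie within $1/2$ of $1$ except with probability smaller than any power of $h$. We have $\ell_n=h\rho_n+O(h^2)$ and $\theta_n=1-\frac h2\sigma_n+O(h^{3/2})$. Thus
\begin{equation}\label{lexp}
\ell_n=\frac h2(\rho_n+\rho_{n+1})-\frac{h^3}{24}J_n+O(h^{7/2}),\qquad
J_n=\rho_n^3+3\rho_n\sigma_n^2-12h^{-2}r_n\rho_n .
\end{equation}

We may assume $\|\xi\|_{C^5}=1$. Let $X(s)=\sum_n\ell_n\xi(x_n+\frac h2)$, so that $X=\la\rho_h,\xi\ra+O(h)$. Differentiate, using $\dot x_n=-h$, (\ref{ldot}) and (\ref{lexp}). After summation by parts, the coefficient of $h\rho_n$ in the linear terms is
\[
\xi(x_n+\tfrac h2)-\xi(x_n-\tfrac h2)-\tfrac h2\big[\xi'(x_n+\tfrac h2)+\xi'(x_n-\tfrac h2)\big]
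=-\tfrac{h^3}{12}\xi'''(x_n)+O(h^5).
\]
The sums have at most $C/h$ terms, so
\[
\dot X=\frac{h^4}{24}\sum_n\big[J_n\xi'(x_n+\tfrac h2)-2\rho_n\xi'''(x_n)\big]+O(h^{7/2}).
\]
Now integrate with $ds=24h^{-3}dt$, and note that $2h^{-2}r_n$ becomes $u_h+v_h$. Since $J_n=O(h^{-1/2})$, replacing the sum by an integral costs $O(h^{1/2})$.
\end{proof}

\section{The Two Sound Waves}

Let $w_h=\int_0^xu_h$ and $\bar w_h=\int_0^xv_h$. By (\ref{sums}), both are $O(1)$ for bounded $x$, with spatial increments $O(|x-y|^{1/2})$. Summing (\ref{dric}) gives, for bounded $x$,
\begin{equation}\label{wh}
w_h(x,t)=\phi_h(x,t)-\phi_h(0,t)+\int_0^x(\phi_h^2+z)+O(h^{1/2}).
\end{equation}
It also gives, for $hk\le1$,
\begin{equation}\label{dholder}
\phi_{n+k}-\phi_n=O((hk)^{1/2}).
\end{equation}
Both statements hold for $\tphi$ too. Summation by parts with (\ref{drho}) gives
\begin{equation}\label{parts}
\la u_h\rho_h,\xi'\ra=-\la w_h,\rho_h\xi''-\rho_h\sigma_h\xi'\ra+O(h^{1/2}\|\xi\|_{C^2}),
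\end{equation}
and the same holds with $v_h,\bar w_h$ in place of $u_h,w_h$.

\begin{thm}\label{tight}
As $h\to0$, the fields $u_h^\pm$ are tight in $C(\R;H^{-\alpha}_\loc)$ for every $\alpha>1/2$, and their primitives $\int_0^xu_h^\pm$ are tight in $C(\R^2)$.
\end{thm}

\begin{proof}
The map $(r,p)(s)\mapsto(r,-p)(-s)$ takes equilibrium chains to equilibrium chains, and exchanges $u_h^+(x,t)$ with $u_h^-(x,-t)$. So we need only consider $u_h$.

Take $z=i$ and keep $x,t,t'$ bounded. By (\ref{approx}) and (\ref{parts}), the bound (\ref{increment}) holds for $\rho_h$ with $\tau=|t-t'|+h^{1/2}$. The mollifier argument following (\ref{increment}) applies unchanged, using (\ref{drho}), (\ref{wh}) and (\ref{dholder}), because its width $\tau^{1/8}$ is at least $h^{1/16}$. It gives
\[
w_h(x,t)-w_h(x,t')=O(\tau^{1/16}).
\]
If $|t-t'|\ge h^7$, this is $O(|t-t'|^\gamma)$ with $\gamma=1/224$. If $|t-t'|\le h^7$, use instead the bound $\partial_tw_h=O(h^{-7/2})$, which is immediate from (\ref{fput}) and (\ref{sizes}). It makes the increment $O(|t-t'|^{1/2})$. Kolmogorov's criterion now gives tightness of $w_h$ in $C(\R^2)$.

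The increment of $w_h$ over a rectangle is $O(\min(|x-y|^{1/2},|t-t'|^\gamma))$. So for each $\nu<1/2$, the local $H^\nu$ norm of $w_h(t)-w_h(t')$ is $O(|t-t'|^{\gamma'})$ for some $\gamma'>0$, while that of $w_h(t)$ is $O(1)$. Kolmogorov's criterion and Rellich's theorem finish the proof.
\end{proof}

In our frame the opposite wave moves at speed $48h^{-2}$, and only its mean survives. Let $m_h$ be the mean of $v_h$ over a period if $L<\infty$, and $m_h=0$ if $L=\infty$. It does not depend on time.

\begin{thm}\label{average}
For every $\zeta\in C_c^\infty(\R^2)$, $\iint(v_h-m_h)\zeta\,dx\,dt\to0$ in $L^2(\mathbb P)$.
\end{thm}

\begin{proof}
Suppose first that $\zeta=\partial_x\zeta_1$ with $\zeta_1\in C_c^\infty(\R^2)$. By (\ref{fput}), (\ref{sizes}) and summation by parts,
\[
\frac d{ds}\ h^{-1}\sum_n(r_n+p_n)\zeta_1(x_n,t)=-2h\la v_h(t),\zeta(t)\ra+O(h^{3/2}).
\]
The left side integrates to zero, so $\iint v_h\zeta=O(h^{1/2})$. Also $\iint m_h\zeta=0$.

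Now let $\xi_R(x)=R^{-1}\xi(x/R)$, where $\xi$ is a test function with integral $1$. A general $\zeta$ differs from $\xi_R(x)\int\zeta(y,t)\,dy$ by a function of the kind just treated. As $h\to0$, the second moment of $\la v_h(t),\xi_R\ra-m_h$ converges, uniformly in $t$, to that of $\la v,\xi_R\ra-m(v)$ under $Q_L$. The latter tends to $0$ as $R\to\infty$.
\end{proof}

\section{Proof of Theorems \ref{flow} and \ref{main}}

By Theorem \ref{tight}, any sequence $h\to0$ has a subsequence along which $(u_h^+,u_h^-)$ converges in law to some $(U^+,U^-)$. By Skorokhod's theorem we may assume that the convergence is almost sure, with locally uniform convergence of the primitives. The pair $u_h^\pm$ determines the chain, so all the estimates above remain valid.

The variables $h^{-2}(r_n\mp p_n)$ have mean $O(h)$, variance $(1+o(1))/h$ and mutual covariance $o(1/h)$. By the central limit theorem, $U^+(t)$ and $U^-(t)$ are independent with law $Q_L$, for each $t$. Also $m_h\to m=m(U^-(t))$, which does not depend on $t$.

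Fix $z$ and $t$, and let $\phi,\tphi,\rho,\sigma$ be associated with $U^+(t)$. By Theorem \ref{dstatic} and (\ref{dholder}), the linear interpolations of $\phi_h(t)$ are tight in $C(\R)$. By (\ref{wh}), any limit point, taken jointly with $U^+(t)$, solves (\ref{miura}) and has nonpositive imaginary part. By Theorem \ref{riccati} it is $\phi$. Hence $\phi_h(t)\to\phi(t)$ locally uniformly in probability, and similarly $\tphi_h(t)\to\tphi(t)$. The moment bounds and (\ref{parts}) now let us pass to the limit, in $L^1(\mathbb P)$, in every term of (\ref{approx}) except the one containing $v_h$.

For that term, (\ref{parts}) shows that $\la v_h\rho_h,\xi'\ra-\la v_h,\rho\xi'\ra\to0$ in $L^1(\mathbb P)$, boundedly in $t$. Let $I$ be a bounded open interval containing the support of $\xi$. The fields $v_h-m_h$ are bounded in $L^2(\Omega\times[t_1,t_2];H^{-1}(I))$, and $\rho\xi'$ belongs to $L^2(\Omega\times[t_1,t_2];H^1_0(I))$. In the second space, finite sums of random variables times deterministic test functions are dense. So Theorem \ref{average} gives
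\[
\int_{t_1}^{t_2}\la v_h,\rho\xi'\ra\,dt\longrightarrow m\int_{t_1}^{t_2}\la\rho,\xi'\ra\,dt\qquad\text{in }L^1(\mathbb P).
\]
Therefore, using (\ref{urho}) in the second line,
\begin{align*}
\la\rho(t_2)-\rho(t_1),\xi\ra&=\int_{t_1}^{t_2}\la\rho^3+3\rho\sigma^2-2\rho_{xx}-6(U^++m)\rho,\xi'\ra\,dt\\
&=-\int_{t_1}^{t_2}\la(2U^++4z+6m)\rho,\xi'\ra\,dt .
\end{align*}
As in Theorem \ref{mkdvthm}, $\rho$ has a continuous version, for which this holds simultaneously for all $\xi,t_1,t_2$. The translation $u(x,t)=U^+(x-6mt,t)$ removes the term $6m$. Each $u(t)$ has law $Q_L$, because $U^+(t)$ is independent of $m$. So $u$ is a white noise solution, which proves existence in Theorem \ref{flow}.

Take two copies of $u$ that are conditionally independent given $u(0)$. They coincide by Theorem \ref{unique}. Hence the conditional law of $u$ given $u(0)$ is a point mass, and this defines $\mathcal S_t$. If $u'$ is any white noise solution, then $\mathcal S_tu'(0)$ is another with the same initial value, and the two are equal by Theorem \ref{unique}. This completes the proof of Theorem \ref{flow}.

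It follows that $U^+$ is given by (\ref{limit}), with $u_0^\pm=U^\pm(0)$. So is $U^-$, by the time reversal used in Theorem \ref{tight}. The law of the limit does not depend on the subsequence, which proves convergence in law.

Finally, suppose that $u_h^\pm(0)\to u_0^\pm$ in probability. Take any joint limit point of $(u_h^+,u_h^-)$ and the pair (\ref{limit}) built from $u_0^\pm$. Its two components have the same initial value, and each is the same function of that value. They are therefore equal, and the convergence holds in probability. \qed

\begin{thebibliography}{GMMP}

\bibitem[AN]{AN} A. Aggarwal and M. Nicoletti, Fluctuations for the Toda lattice, arXiv:2604.14346.

\bibitem[BKP]{BKP} D. Bambusi, T. Kappeler and T. Paul, From Toda to KdV, Nonlinearity 28 (2015).

\bibitem[BP]{BP} D. Bambusi and A. Ponno, On metastability in FPU, Comm. Math. Phys. 264 (2006).

\bibitem[Be]{Be} C. Bennewitz, A proof of the local Borg-Marchenko theorem, Comm. Math. Phys. 218 (2001).

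\bibitem[CM]{CM} S. Cambronero and H. P. McKean, The ground state eigenvalue of Hill's equation with white noise potential, Comm. Pure Appl. Math. 52 (1999).

\bibitem[CKV]{CKV} A. Chapouto, R. Killip and M. Vi\c san, Bounded solutions of KdV: uniqueness and the loss of almost periodicity, Duke Math. J. 173 (2024).

\bibitem[FFM]{FFM} W. E. Ferguson, H. Flaschka and D. W. McLaughlin, Nonlinear normal modes for the Toda chain, J. Comput. Phys. 45 (1982).

\bibitem[GJ]{GJ} P. Gon\c calves and M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem[GMMP]{GMMP} T. Grava, A. Maspero, G. Mazzuca and A. Ponno, Adiabatic invariants for the FPUT and Toda chain in the thermodynamic limit, Comm. Math. Phys. 380 (2020).

\bibitem[GP]{GP} M. Gubinelli and N. Perkowski, Energy solutions of KPZ are unique, J. Amer. Math. Soc. 31 (2018).

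\bibitem[HKY]{HKY} Y. Hong, C. Kwak and C. Yang, On the Korteweg-de Vries limit for the Fermi-Pasta-Ulam system, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem[KvM]{KvM} M. Kac and P. van Moerbeke, On an explicitly soluble system of nonlinear differential equations related to certain Toda lattices, Adv. Math. 16 (1975).

\bibitem[KT]{KT} T. Kappeler and P. Topalov, Global wellposedness of KdV in $H^{-1}(\mathbb T,\R)$, Duke Math. J. 135 (2006).

\bibitem[KMV]{KMV} R. Killip, J. Murphy and M. Vi\c san, Invariance of white noise for KdV on the line, Invent. Math. 222 (2020).

\bibitem[KV]{KV} R. Killip and M. Vi\c san, KdV is well-posed in $H^{-1}$, Ann. of Math. 190 (2019).

\bibitem[KL1]{KL1} H. Koch and R. Liu, The Korteweg-de Vries limit for the global dynamics of the Toda lattice, arXiv:2605.07532.

\bibitem[KL2]{KL2} H. Koch and R. Liu, The Fermi-Pasta-Ulam system and the Korteweg-de Vries equation: a low-regularity continuum limit, arXiv:2609.27190.

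\bibitem[KY]{KY} C. Kwak and C. Yang, Periodic FPU system: continuum limit to KdV via regularization and Fourier analysis, preprint (2025).

\bibitem[MQR]{MQR} K. Matetski, J. Quastel and D. Remenik, Polynuclear growth and the Toda lattice, preprint (2022).

\bibitem[QV]{QV} J. Quastel and B. Valk\'o, KdV preserves white noise, Comm. Math. Phys. 277 (2008).

\bibitem[Sa]{Sa} N. Saitoh, A transformation connecting the Toda lattice and the K-dV equation, J. Phys. Soc. Japan 49 (1980).

\bibitem[SW]{SW} G. Schneider and C. E. Wayne, Counter-propagating waves on fluid surfaces and the continuum limit of the Fermi-Pasta-Ulam model, in International Conference on Differential Equations (Berlin, 1999), World Scientific, 2000.

\bibitem[Te]{Te} G. Teschl, Jacobi Operators and Completely Integrable Nonlinear Lattices, Amer. Math. Soc., 2000.

\bibitem[ZK]{ZK} N. J. Zabusky and M. D. Kruskal, Interaction of ``solitons'' in a collisionless plasma and the recurrence of initial states, Phys. Rev. Lett. 15 (1965).

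\end{thebibliography}

\end{document}
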